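\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bC}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cb}{\mathbf c}
\newcommand{\gb}{\mathbf g}

\title[Characters of stable linear groups]{The Characters of Stable Linear Groups\\ over Arbitrary Rings and an Application}
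\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the indecomposable characters of the infinite general linear
group over an arbitrary ring. Each of them is the probability of fixing a
random vector with entries in a compact module, multiplied by a character of
a relative $\mathrm K_1$-group. The proof attaches a projection to every
finitely generated submodule of the natural module and interprets these
projections geometrically. In particular we list the characters of
$\SL_\infty(\bZ)$ and of $\GL_\infty(\bZ/p^\ell)$. We apply the
classification to find the limits of the normalized irreducible characters of
the finite groups $\GL_n(\bZ/m)$ as $n$ grows, uniformly in $m$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Matrices over fields}\label{fields}
Let $G$ be a discrete group and let $\bT$ be the group of complex numbers of
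modulus one. A \emph{character} of $G$ is a positive definite class function
$\chi:G\to\bC$ with $\chi(1)=1$. The characters form a convex set, compact
under pointwise convergence, whose extreme points are called
\emph{indecomposable}. For a finite group these are the irreducible
characters divided by their degrees. In general they parameterize the factor
representations of finite type. We write $\delta$ for the indicator function
of the identity.

Thoma \cite{Th} found the indecomposable characters of the infinite symmetric
group. The linear analogue of this group is
$\GL(k)=\bigcup_n\GL_n(k)$, where $k$ is a field and $g\in\GL_n(k)$ is
identified with $\mathrm{diag}(g,1)\in\GL_{n+1}(k)$. Its indecomposable
characters are known from the work of Kirillov \cite{Ki} and Skudlarek
\cite{Sk}. When $k$ has $q$ elements they are $\delta$ and the functions
\begin{equation}\label{skudlarek}
g\mapsto\omega(\det g)\,q^{-m\operatorname{rank}(g-1)},\qquad
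m\in\bZ_{\ge0},\quad \omega\in\Hom(k^\times,\bT).
\end{equation}
When $k$ is infinite only $\delta$ and the functions $\omega\circ\det$ occur.

\subsection{Matrices over rings}
Let $R$ be an associative ring with identity. Define $\GL(R)$ as in
\S\ref{fields}, and let $\E(R)$ be the subgroup generated by the elementary
matrices. The examples to keep in mind are $\bZ$, for which
$\E(\bZ)=\SL_\infty(\bZ)$, a complete discrete valuation ring $\fo$ with
maximal ideal $\mathfrak p$ and finite residue field, and the quotients
$\fo_\ell=\fo/\mathfrak p^\ell$. We consider two problems.

\begin{problem}\label{p1}
Classify the indecomposable characters of $\GL(R)$ and $\E(R)$.
\end{problem}

\begin{problem}\label{p2}
Find the limits, as $n\to\infty$, of the normalized irreducible characters of
the finite groups $\GL_n(\bZ/m)$ and $\GL_n(\fo_\ell)$.
\end{problem}

To the best of our knowledge Problem~\ref{p1} has been open already for
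$R=\bZ/p^2$ and for $R=\bZ$. The closest results concern matrices of a fixed
size. Bekka \cite{Be} described the characters of $\SL_n(\bZ)$, $n\ge3$, in
terms of those of its finite quotients. Lavi and Levit \cite{LL} showed that
for a commutative Noetherian ring $R$ and large $n$, the indecomposable
characters of $\E_n(R)$ are induced from finite dimensional representations.
These theorems take the irreducible characters of finite groups such as
$\SL_n(\bZ/p^2)$ as given. Classifying those for all $n$ is a wild problem
(see the survey \cite{St}), so one cannot pass to the limit in explicit
formulae, as Vershik and Kerov did for the symmetric groups \cite{VK}. In
infinite rank, invariant random submodules were classified over finite fields
by Gnedin and Olshanski \cite{GO} and over $\bZ$ by Bowen, Grigorchuk and
Kravchenko \cite{BGK}. Invariant measures on infinite matrices over local
fields were classified by Bufetov and Qiu \cite{BQ}.

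We solve Problem~\ref{p1} for every ring, with no assumption of
commutativity, finiteness or countability. For a right $R$-module $N$, let
$I_N$ be the ideal of all $r\in R$ such that $Nr$ is finite.
Theorem~\ref{main} says that the indecomposable characters of $\GL(R)$ are
exactly the functions
\[
g\mapsto
\begin{cases}
\theta(g)\,|N^n(g-1)|^{-1}&\text{if } g\equiv1 \bmod I_N,\\
0&\text{otherwise},
\end{cases}
\qquad (g\in\GL_n(R)),
\]
where $N$ is a right $R$-module and $\theta\in\Hom(\mathrm K_1(R,I_N),\bT)$.
The indecomposable characters of $\E(R)$ are their restrictions. Vershik
\cite{Ve} asked for which groups the characters arise as measures of fixed
point sets. We find that the answer for $\E(R)$ is governed by the stable
congruence subgroup problem: it is positive for $\bZ$ and negative for
$\bZ[i]$. Problem~\ref{p2} is solved in Section~\ref{finite}.

Our method resembles the treatment of Murphy bases by Onn and Singla
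\cite{OS}, which builds on \cite{BO}. Murphy's basis is made from averages
over parabolic subgroups. Onn and Singla read its elements as operators which
factor through a smaller flag. Products are then governed by a lattice, the
transition to the basis of orbits is triangular, and the description survives
the passage from fields to rings. We work
in the von Neumann algebra of a character. There we attach an
average $\cb_K$ to each finitely generated submodule $K$. The trace of $g$
factors through the image $K$ of $g-1$, and $g$ multiplies $\cb_K$ by a
scalar. The module $N$ appears when the $\cb_K$ are expressed in geometric
terms. Projections onto the fixed vectors of subgroups were used to classify
characters of permutation groups by Dudko and Medynets \cite{DM}, and
averaging conjugates over an abelian subgroup is familiar from \cite{Ki,Be}.

\section{Preliminaries}

\subsection{Stable linear groups}
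Let $V=R^{(\bN)}$ be the right $R$-module of columns with finitely many
nonzero entries. A matrix indexed by $\bN\times\bN$ is \emph{finitary} if it
has finitely many nonzero entries. We view finite matrices as finitary ones by
adding zeros, except that elements of $\GL_n(R)$ are extended by the identity.
For $g\in\GL(R)$ put
\[
K(g)=(g-1)V,
\]
and let $\supp g$ be the set of indices of the nonzero rows and columns of
$g-1$. For a finitely generated submodule $K\subset V$, let $\supp K$ be the
finite set of coordinates which do not vanish on $K$.

A finitary matrix $X$ is \emph{off-diagonal} if no index labels both a nonzero
row and a nonzero column. In that case $1+X$ is the product of the elementary
matrices $e_{ij}(X_{ij})$, so it lies in $\E(R)$. The matrix of an even
finitary permutation also lies in $\E(R)$, because it comes from
$\SL_\infty(\bZ)=\E(\bZ)$. Thus every bijection between finite sets of indices
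is induced by a permutation matrix in $\E(R)$.

For a two-sided ideal $I$, let $\GL(I)$ be the kernel of
$\GL(R)\to\GL(R/I)$, and let $\E(R,I)$ be the normal subgroup of $\E(R)$
generated by the $e_{ij}(a)$ with $a\in I$. The relative Whitehead lemma
\cite[Chapter~V]{Ba} states that
\begin{equation}\label{whitehead}
[\GL(R),\GL(I)]=\E(R,I).
\end{equation}
The quotient $\GL(I)/\E(R,I)$ is the abelian group $\mathrm K_1(R,I)$.

Until the end of Section~\ref{description} we fix a group $G$ with
$\E(R)\subset G\subset\GL(R)$, and we put $G(I)=G\cap\GL(I)$.

\subsection{Characters and traces}
We recall the following facts from \cite[Chapter~11]{BH}. A character $\chi$
of $G$ determines a von Neumann algebra $\cM$ with a faithful normal tracial
state $\tau$, and a homomorphism $\pi$ from $G$ to the unitary group of $\cM$,
such that $\pi(G)$ generates $\cM$ and $\chi=\tau\circ\pi$. The algebra $\cM$
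acts by left multiplication on its completion $L^2(\cM)$ with respect to
$\langle a,b\rangle=\tau(b^*a)$. The character is indecomposable if and only
if the centre of $\cM$ is $\bC$.

For $S\subset\bN$, let $\cM_S$ be the von Neumann algebra generated by the
$\pi(g)$ with $\supp g\subset S$. Criteria of the following kind go back to
Thoma \cite{Th}.

\begin{lem}\label{multiplicative}
A character $\chi$ of $G$ is indecomposable if and only if
$\chi(gh)=\chi(g)\chi(h)$ for all $g,h\in G$ with disjoint supports. In that
case
\begin{equation}\label{independence}
\tau(ab)=\tau(a)\tau(b)\qquad
(a\in\cM_S,\ b\in\cM_{S'},\ S\cap S'=\emptyset).
\end{equation}
\end{lem}

\begin{proof}
Let $\chi$ be indecomposable. Let $h_m$ be the conjugate of $h$ by a
permutation matrix in $\E(R)$ which fixes $\supp g$ pointwise and moves
$\supp h$ beyond $m$. A weak limit point of the sequence $\pi(h_m)$ commutes
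with $\pi(G)$ and has trace $\chi(h)$, so it is the scalar $\chi(h)$. Since
$\chi(gh)=\tau(\pi(g)\pi(h_m))$ for all $m$, we get
$\chi(gh)=\chi(g)\chi(h)$. Linearity and weak continuity in each variable
give \eqref{independence}.

Conversely, assume that $\chi$ is multiplicative, and let $z\in\cM$ be a
central projection. Choose $a_m$ in the span of $\pi(G)$ with $a_m\to z$ in
$L^2(\cM)$. Conjugate $a_m$ by a permutation matrix to obtain $a_m'$, such
that the group elements in $a_m'$ have supports disjoint from those in $a_m$.
As $z$ is central, $a_m'\to z$ as well. Hence
\[
\tau(z)=\lim\langle a_m,a_m'\rangle=\lim|\tau(a_m)|^2=\tau(z)^2,
\]
and $z$ is $0$ or $1$.
\end{proof}

\subsection{Characters attached to modules}
Let $N$ be a right $R$-module, and let $N^\infty$ be the group of rows over
$N$ with finitely many nonzero entries. For a finitary matrix $X$ put
\[
\varphi_N(X)=|N^\infty X|^{-1},
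\]
which means $0$ if $N^\infty X$ is infinite. The set
$I_N=\{r\in R\mid Nr\text{ is finite}\}$ is a two-sided ideal, and
$\varphi_N(X)\ne0$ if and only if all entries of $X$ lie in $I_N$.

\begin{defn}
Let $\theta:G(I_N)\to\bT$ be a homomorphism which is trivial on $\E(R,I_N)$.
Extend $\theta$ by zero to $G$ and define
\[
\chi_{N,\theta}(g)=\theta(g)\,\varphi_N(g-1),\qquad g\in G.
\]
\end{defn}

\begin{prop}\label{existence}
The function $\chi_{N,\theta}$ is an indecomposable character of $G$.
\end{prop}

\begin{proof}
Let $Y$ be the Pontryagin dual of the discrete group $N^\infty$, with Haar
probability measure $\nu$. The group $G$ acts on $Y$ by automorphisms, which
preserve $\nu$. The fixed point set of $g$ is the annihilator of
$N^\infty(g-1)$, so
\begin{equation}\label{fixed}
\varphi_N(g-1)=\nu(\Fix g).
\end{equation}
For $g_1,\dots,g_s\in G$ and $\xi\in Y$, the matrix with $(i,j)$ entry $1$ if
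$g_i\xi=g_j\xi$ and $0$ otherwise is positive semidefinite. Integrating over
$\xi$ shows that \eqref{fixed} is a character.

The extension by zero of a positive definite function on a subgroup is
positive definite, and $\theta$ is a class function by \eqref{whitehead}. So
$\chi_{N,\theta}$ is a product of two characters, and hence a character.

Suppose that $g$ and $h$ have disjoint supports. Then $gh\in G(I_N)$ if and
only if $g,h\in G(I_N)$, and
$N^\infty(gh-1)=N^\infty(g-1)\oplus N^\infty(h-1)$. Now apply
Lemma~\ref{multiplicative}.
\end{proof}

\section{A description of the indecomposable characters}\label{description}

In \S\ref{cells} and \S\ref{geometric} we fix an indecomposable character
$\chi$ of $G$, with associated triple $(\cM,\tau,\pi)$. The letters $K$ and
$L$ stand for finitely generated submodules of $V$.

\subsection{Cell projections}\label{cells}
For a set $J\subset\bN$ disjoint from $\supp K$, let $U(K,J)$ consist of the
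matrices $1+X$, where $X$ is finitary, its columns lie in $K$, and its columns
with index outside $J$ vanish. Such matrices $X$ are off-diagonal, and the
product of any two of them is zero. Thus $U(K,J)$ is an abelian subgroup of
$\E(R)$.

Let $\cb(K,J)$ be the orthogonal projection of $L^2(\cM)$ onto the vectors
fixed by $\pi(U(K,J))$. It belongs to the von Neumann algebra generated by
$\pi(U(K,J))$, and so
\begin{equation}\label{location}
\cb(K,J)\in\cM_{\supp K\,\cup\,J}.
\end{equation}

\begin{lem}\label{tail}
The projection $\cb(K,J)$ is the same for all infinite sets $J$ disjoint from
$\supp K$.
\end{lem}

\begin{proof}
Let $J_0$ be the complement of $\supp K$. For a finite set $F\subset J_0$, the
number $\tau(\cb(K,F))$ depends only on $|F|$, as one sees by conjugating with
permutation matrices. The projection $\cb(K,J)$ is the decreasing limit of the
$\cb(K,F)$ over the finite subsets $F$ of $J$. Since $\tau$ is normal,
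$\tau(\cb(K,J))=\tau(\cb(K,J_0))$. As $\cb(K,J_0)\le\cb(K,J)$ and $\tau$ is
faithful, the two projections are equal.
\end{proof}

We denote this projection by $\cb_K$ and call it the \emph{cell projection}
of $K$.

\begin{prop}\label{rules}\qquad
\begin{enumerate}
\item[(a)] $\cb_K\cb_L=\cb_{K+L}$.
\item[(b)] $\pi(g)\cb_K\pi(g)^{-1}=\cb_{gK}$ for all $g\in G$.
\item[(c)] If $K_1,\dots,K_s$ have pairwise disjoint supports, then
$\tau(\cb_{K_1}\cdots\cb_{K_s})=\prod_i\tau(\cb_{K_i})$.
\item[(d)] Let $y=x(1+X)x^{-1}$ with $x\in G$ and $X$ off-diagonal. If
$K(y)\subset K$, then $\pi(y)\cb_K=\cb_K$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Take an infinite set $J$ disjoint from both supports. The abelian group
$U(K+L,J)$ is the product of its subgroups $U(K,J)$ and $U(L,J)$.

(b) If $J$ is disjoint from $\supp K\cup\supp g$, then
$gU(K,J)g^{-1}=U(gK,J)$.

(c) Choose pairwise disjoint infinite sets $J_i$ which avoid all the supports.
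Write $\cb_{K_i}=\cb(K_i,J_i)$, and use \eqref{location} and
\eqref{independence}.

(d) Put $L=XV$. The support of $L$ is the set of nonzero rows of $X$, so
$1+X\in U(L,\bN\setminus\supp L)$ and $\pi(1+X)\cb_L=\cb_L$. By (b) we have
$\pi(y)\cb_{xL}=\cb_{xL}$. Since $xL=K(y)\subset K$, part (a) gives
$\cb_K=\cb_{xL}\cb_K$, and the claim follows.
\end{proof}

The next proposition reduces the value of $\chi$ at $g$ to the single cell
$K(g)$.

\begin{prop}\label{factor}
Let $g\in G$ and $K=K(g)$.
\begin{enumerate}
\item[(a)] $\chi(g)=\tau(\pi(g)\cb_K)$.
\item[(b)] If $\cb_K\ne0$, there is a unique $\theta(g)\in\bT$ such that
$\pi(g)\cb_K=\theta(g)\cb_K$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $n$ with $g\in\GL_n(R)$.

(a) Put $J=\{n+1,n+2,\dots\}$. Let $Z$ be a finitary matrix whose nonzero rows
are among the first $n$ and whose nonzero columns have indices in $J$. Then
$Zg=Z$ and $Z^2=0$, so
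\[
(1-Z)\,g\,(1+Z)=\bigl(1+(g-1)Z\bigr)\,g .
\]
As $Z$ varies, $1+(g-1)Z$ runs over $U(K,J)$. Therefore
\[
\chi(g)=\langle\pi(u)\pi(g),1\rangle\qquad\text{for all }u\in U(K,J).
\]
By the mean ergodic theorem, the closed convex hull of the vectors
$\pi(u)\pi(g)$ in $L^2(\cM)$ contains $\cb_K\pi(g)$. Hence
$\chi(g)=\tau(\cb_K\pi(g))$.

(b) Work with $n$-by-$n$ blocks. Put $g'=\mathrm{diag}(1,g)$ and $K'=K(g')$.
A permutation matrix in $\E(R)$ conjugates $g$ to $g'$ and maps $K$ to $K'$.
With $X=g-1$ and $X'=g^{-1}-1=-Xg^{-1}$, we have Whitehead's identity
\[
\begin{pmatrix}g&0\\0&g^{-1}\end{pmatrix}=
\begin{pmatrix}1&X\\0&1\end{pmatrix}\cdot
\left[\begin{pmatrix}1&0\\1&1\end{pmatrix}
\begin{pmatrix}1&X'\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-1&1\end{pmatrix}\right]\cdot
\begin{pmatrix}1&0\\-X&1\end{pmatrix}.
\]
The bracket equals
$1+\left(\begin{smallmatrix}-X'&X'\\-X'&X'\end{smallmatrix}\right)$, and
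$X'R^n=XR^n$. So each of the three factors $y$ has the form required in
Proposition~\ref{rules}(d), with $K(y)\subset K+K'$. It follows that
\[
\pi(g)\pi(g')^{-1}\cb_K\cb_{K'}=\cb_K\cb_{K'} .
\]
Since $g'K=K$, the left hand side is the product of $\pi(g)\cb_K$ and
$\pi(g')^{-1}\cb_{K'}$. By Lemma~\ref{tail} and \eqref{location}, these two
elements lie in algebras $\cM_S$ and $\cM_{S'}$ with $S\cap S'=\emptyset$.
Moreover
\[
\tau(\pi(g')^{-1}\cb_{K'})=\tau(\pi(g)^{-1}\cb_K)
=\overline{\tau(\pi(g)\cb_K)} .
\]
Taking traces and using \eqref{independence} we obtain
$|\tau(\pi(g)\cb_K)|^2=\tau(\cb_K)^2$. Thus the vectors $\pi(g)\cb_K$ and
$\cb_K$ of $L^2(\cM)$, which have the same norm, give equality in the
Cauchy--Schwarz inequality. They are therefore proportional.
\end{proof}

\subsection{Geometric interpretation of the cell projections}\label{geometric}
By Proposition~\ref{rules}(a) the cell projections generate a commutative
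$C^*$-algebra with identity $\cb_0$. Let $\Omega$ be its spectrum and let
$\mu$ be the probability measure on $\Omega$ given by $\tau$. For
$\xi\in\Omega$ put
\[
W_\xi=\{v\in V\mid \xi(\cb_{vR})=1\}.
\]
Proposition~\ref{rules}(a) shows that $W_\xi$ is a submodule of $V$, and that
$\xi(\cb_K)=1$ if and only if $K\subset W_\xi$. In other words, $\cb_K$ is the
indicator function of the event that the random submodule $W_\xi$
contains~$K$.

\begin{remark}
Suppose that $R$ is finite. For $L\subset R^n$ let $\gb_L$ be the indicator
function of the event $W_\xi\cap R^n=L$. The $\gb_L$ are orthogonal
projections, permuted by $G\cap\GL_n(R)$ in the same way as the submodules,
and
\[
\cb_K=\sum_{K\subset L\subset R^n}\gb_L\qquad(K\subset R^n).
\]
This is the counterpart of the triangular transition between the cellular and
the geometric bases in \cite{OS}.
\end{remark}

\begin{prop}\label{module}
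There is a right $R$-module $N$ such that $\tau(\cb_{XV})=\varphi_N(X)$ for
every finitary matrix $X$.
\end{prop}

\begin{proof}
Let $R_0$ be a countable unital subring of $R$ and put $V_0=R_0^{(\bN)}$. We
first find an $R_0$-module with the required property for all matrices
over~$R_0$.

Let $X$ be an $n$-by-$m$ matrix over $R_0$. Put $K=XR^m\subset R^n$ and
$t=\tau(\cb_K)$. For $i\ge0$ let $\iota_i:R^n\to V$ be the inclusion of the
coordinates $in+1,\dots,(i+1)n$. For a map $Z:R^n\to V$ whose matrix has
entries in $R_0$, consider the events
\[
\Omega_i(X,Z)=\{\xi\in\Omega\mid(\iota_i-Z)K\subset W_\xi\}.
\]
Choose $i_0$ such that the nonzero rows of $Z$ are among the first $i_0n$, and
let $F$ be a finite set of integers $i\ge i_0$. The matrix
$\sum_{i\in F}Z\iota_i^{\mathrm T}$ is off-diagonal. So
$x=1-\sum_{i\in F}Z\iota_i^{\mathrm T}$ lies in $\E(R)$, and
$x\iota_i=\iota_i-Z$ for $i\in F$. Parts (b) and (c) of
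Proposition~\ref{rules} give
\[
\mu\Bigl(\bigcap_{i\in F}\Omega_i(X,Z)\Bigr)
=\tau\Bigl(\prod_{i\in F}\cb_{x\iota_iK}\Bigr)
=\tau\Bigl(\prod_{i\in F}\cb_{\iota_iK}\Bigr)=t^{|F|}.
\]
Thus the events $\Omega_i(X,Z)$ with $i\ge i_0$ are independent, each of
probability $t$. By the strong law of large numbers, for almost every $\xi$
the set of $i$ with $\xi\in\Omega_i(X,Z)$ has density $t$. There are only
countably many pairs $(X,Z)$, so we may fix a point $\xi$ for which this holds
for all of them.

Let $N_0=V_0/(V_0\cap W_\xi)$. The columns of $Z$ define a row
$\bar Z\in N_0^n$, and every row arises in this way. We have
$\xi\in\Omega_i(X,Z)$ if and only if $\bar\iota_iX=\bar ZX$. Hence the
sequence $(\bar\iota_iX)_i$, which lies in $N_0^nX$, takes every value in
$N_0^nX$ with the same density $t$. If $N_0^nX$ is finite, these densities add
up to $1$ and $t=|N_0^nX|^{-1}$. If it is infinite, then $t=0$. In both cases
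$t=\varphi_{N_0}(X)$.

For countable $R$ we take $R_0=R$ and the proof is finished. In general, we
have shown that each $\tau(\cb_{XV})^{-1}$ is a positive integer or $\infty$.
Consider the first order language of abelian groups with a function symbol for
each $r\in R$. The axioms of a right $R$-module and the conditions
$|N^nX|=\tau(\cb_{XV})^{-1}$ form a set of sentences in this language, where
the value $\infty$ is expressed by infinitely many inequalities. Finitely many
of these sentences involve only the elements of a countable subring $R_0$, and
so they hold in the module $N_0$ constructed above. The compactness theorem
provides a module $N$ in which all of them hold.
\end{proof}

\begin{thm}\label{main}
Let $R$ be a ring and let $G$ be a group with $\E(R)\subset G\subset\GL(R)$.
The indecomposable characters of $G$ are precisely the functions
$\chi_{N,\theta}$, where $N$ is a right $R$-module and
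$\theta\in\Hom(G(I_N)/\E(R,I_N),\bT)$. Moreover,
$\chi_{N,\theta}=\chi_{N',\theta'}$ if and only if $\varphi_N=\varphi_{N'}$
and $\theta=\theta'$.
\end{thm}

\begin{proof}
These functions are indecomposable characters by Proposition~\ref{existence}.
Conversely, given $\chi$, take $N$ from Proposition~\ref{module} and put
$I=I_N$. Then $\cb_K\ne0$ if and only if the vectors of $K$ have all their
entries in $I$. By Proposition~\ref{factor}, $\chi$ vanishes outside $G(I)$,
and
\[
\chi(g)=\theta(g)\,\tau(\cb_{K(g)})=\theta(g)\,\varphi_N(g-1)
\qquad(g\in G(I)).
\]
Let $g,h\in G(I)$ and $K=K(g)+K(h)$. Then $\cb_K\ne0$, and $K(gh)\subset K$
because $gh-1=(g-1)h+(h-1)$. By Propositions~\ref{rules}(a) and
\ref{factor}(b), we have $\pi(y)\cb_K=\theta(y)\cb_K$ for $y=g,h,gh$. Hence
$\theta(gh)=\theta(g)\theta(h)$. Proposition~\ref{rules}(d) shows that
$\theta$ is trivial on the conjugates of $e_{ij}(a)$ with $a\in I$, and so on
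$\E(R,I)$. Thus $\chi=\chi_{N,\theta}$.

Finally, $\chi_{N,\theta}(1+X)=\varphi_N(X)$ for off-diagonal $X$. Any
finitary matrix becomes off-diagonal when its columns are shifted far enough,
and this does not change $\varphi_N$. So $\chi_{N,\theta}$ determines
$\varphi_N$, and then also $I_N$ and $\theta$.
\end{proof}

\begin{cor}
The modulus of any nonzero value of an indecomposable character of $G$ is the
reciprocal of a positive integer.
\end{cor}

\subsection{Special rings}
For a field, Theorem~\ref{main} gives back the lists in \S\ref{fields}; the
integer $m$ in \eqref{skudlarek} is $\dim N$. For the rings below we use three
known results.

\begin{enumerate}
\item A module over a principal ideal domain which is killed by a nonzero
element is a direct sum of cyclic modules \cite[Theorem~6]{Ka}.
\item If $R$ is commutative and local, then $\E(R,I)$ is the kernel of the
determinant on $\GL(I)$ \cite[Chapter~V, \S9]{Ba}.
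\item If $R$ is the ring of integers of a number field, then
$\E(R)=\SL_\infty(R)$. The equality $\E(R)\cap\GL(I)=\E(R,I)$ holds for all
ideals $I$ if and only if the field has a real embedding \cite{BMS}.
\end{enumerate}

\begin{cor}\label{integers}
The indecomposable characters of $\SL_\infty(\bZ)$ are $\delta$ and the
pairwise distinct functions
\[
\chi_{m,A}(g)=
\begin{cases}
|A^\infty(g-1)|^{-1}&\text{if } g\equiv1\bmod m,\\
0&\text{otherwise},
\end{cases}
\]
where $m\ge1$ and $A$ runs over the isomorphism classes of finite abelian
groups with no nonzero direct summand killed by $m$.
\end{cor}

\begin{proof}
By (3), $\theta$ is always trivial. If $I_N=0$, the character is $\delta$. If
$I_N=m\bZ$ with $m\ge1$, then $mN$ is finite. By (1), $N$ is a direct sum of
cyclic groups of prime power order, and all but finitely many of them are
killed by $m$. Let $A$ be the sum of the others. Then
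$N^\infty X=A^\infty X$ whenever $X\equiv0\bmod m$, so the character is
$\chi_{m,A}$.

Conversely, $\delta$ arises from $N=\bZ$ and $\chi_{m,A}$ from
$N=(\bZ/m)^{(\bN)}\oplus A$. The values of $\chi_{m,A}$ at the matrices
$e_{12}(r)$ determine $m$ and the orders $|rA|$ for $r\in m\bZ$. These
determine the group $mA$, and hence $A$.
\end{proof}

\begin{cor}\label{local}
The indecomposable characters of $\GL(\fo_\ell)$ are the functions
\begin{equation}\label{localformula}
g\mapsto\omega(\det g)\prod_{j=1}^{\ell}|\fo_j^\infty(g-1)|^{-m_j},
\end{equation}
where $\omega\in\Hom(\fo_\ell^\times,\bT)$ and $m_j\in\{0,1,\dots,\infty\}$.
Here $1^{-\infty}=1$ and $s^{-\infty}=0$ for $s>1$. The indecomposable
characters of the discrete group $\GL(\fo)$ are $\delta$ and the functions
\eqref{localformula} with $\ell\ge1$ arbitrary and
$\omega\in\Hom(\fo^\times,\bT)$.
\end{cor}

\begin{proof}
An $\fo$-module $N$ with $I_N\ne0$ is a module over some $\fo_\ell$. By (1) it
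is a direct sum of the modules $\fo_j$, and we let $m_j$ be their
multiplicities. By (2), $\theta$ factors through the determinant. A
homomorphism from a subgroup of the units to $\bT$ extends to all the units.
\end{proof}

Call a character \emph{geometric} if it has the form $g\mapsto\nu(\Fix g)$ for
an action preserving a probability measure $\nu$. The following answers
Vershik's question for the groups $\E(R)$.

\begin{cor}
All indecomposable characters of $\E(R)$ are geometric if and only if
$\E(R)\cap\GL(I)=\E(R,I)$ for every ideal $I$. For the ring of integers of a
number field, this happens if and only if the field has a real embedding.
\end{cor}

\begin{proof}
If $\theta$ is trivial, then $\chi_{N,\theta}$ is geometric by \eqref{fixed}.
Otherwise it takes a value outside $[0,1]$ and is not geometric. Every ideal
$I$ equals $I_N$ for $N=(R/I)^{(\bN)}$, and a nontrivial abelian group has a
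nontrivial homomorphism to $\bT$. The last assertion follows from (3).
\end{proof}

\section{The Finite Case}\label{finite}

A pointwise limit of normalized irreducible characters of the groups
$\GL_n(\fo_\ell)$ is a character of $\GL(\fo_\ell)$. To solve
Problem~\ref{p2} we have to show that it is indecomposable. Over a finite
ring, two random conjugates of given elements need not commute with high
probability, even in large rank. So Lemma~\ref{multiplicative} does not apply
directly, and we first extend it using Theorem~\ref{main}.

\subsection{Generic position}
Let $A$ be a ring and fix $d\ge1$. Let $\iota:A^d\to A^n$ and
$\rho:A^n\to A^d$ be the inclusion of, and the projection onto, the first $d$
coordinates. We call $x\in\GL_n(A)$ \emph{generic} if the matrix
$(\iota\ \ x\iota)$ has a left inverse and the matrix
$\left(\begin{smallmatrix}\rho\\ \rho x^{-1}\end{smallmatrix}\right)$ has a
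right inverse. For $g,h\in\GL_d(A)$ we write $g\oplus h=\mathrm{diag}(g,h)$.

\begin{lem}\label{generic}
Let $g,h\in\GL_d(A)$ and let $x\in\GL_n(A)$ be generic. Then
$\psi(gxhx^{-1})=\psi(g\oplus h)$ for every character $\psi$ of $\GL(A)$.
\end{lem}

\begin{proof}
By the Krein--Milman theorem and Theorem~\ref{main}, we may assume that
$\psi=\chi_{N,\theta}$. With the $d$-by-$d$ matrices $a=g-1$ and $b=h-1$, we
have
\[
gxhx^{-1}-1=\begin{pmatrix}\iota&x\iota\end{pmatrix}
\begin{pmatrix}a&0\\0&b\end{pmatrix}
\begin{pmatrix}1&\rho x\iota\,b\\0&1\end{pmatrix}
\begin{pmatrix}\rho\\ \rho x^{-1}\end{pmatrix}.
\]
On rows over $N$, the first factor acts surjectively and the last two act
injectively. So $\varphi_N(gxhx^{-1}-1)=\varphi_N(a)\varphi_N(b)$. If this
number is zero, both sides of the assertion vanish. Otherwise
$g,h\in\GL(I_N)$, and $\theta$ takes the value $\theta(g)\theta(h)$ at both
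elements.
\end{proof}

\begin{lem}\label{bounded}
Let $A$ be $\bZ/m$ or $\fo_\ell$, and let $n\ge4d$.
\begin{enumerate}
\item[(a)] The proportion of elements of $\GL_n(A)$ which are not generic is
at most $2\sum_{q\ge2}q^{2d-n}$.
\item[(b)] For every generic $x\in\GL_n(A)$ there is a generic
$y\in\GL_{4d}(A)$ such that $gxhx^{-1}$ and $gyhy^{-1}$ are conjugate in
$\GL_n(A)$ for all $g,h\in\GL_d(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $A$ is a product of local rings whose residue fields have distinct
orders, and genericity can be tested over the residue fields.

(a) Over a field with $q$ elements, a random $d$-dimensional subspace meets a
given one nontrivially with probability at most
$(q^d-1)^2/(q^n-1)\le q^{2d-n}$. Apply this to columns and to rows, and sum
over the residue fields.

(b) We may assume that $A$ is local. The modules $B=\iota A^d+x\iota A^d$ and
$C=\ker\rho\cap\ker\rho x^{-1}$ are free direct summands of $A^n$, of ranks
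$2d$ and $n-2d$. Choose $n-4d$ vectors of $C$ whose reductions are linearly
independent modulo the reduction of $B$, and let $Q$ be their span. Extending
a basis of $B\oplus Q$ to a basis of $A^n$ gives $A^n=P\oplus Q$, with $P$
free of rank $4d$ and $B$ a direct summand of $P$. The elements $g$ and
$xhx^{-1}$ preserve $P$ and fix $Q$ pointwise. Furthermore
\[
P=\iota A^d\oplus(P\cap\ker\rho)=x\iota A^d\oplus(P\cap\ker\rho x^{-1}),
\]
and both complements are free of rank $3d$. Use the first decomposition to
identify $P$ with $A^{4d}$. Let $y$ be an automorphism of $P$ which satisfies
$y\iota=x\iota$ and maps the first complement onto the second. Then
$\rho y^{-1}=\rho x^{-1}$ on $P$. Hence $y$ is generic, and
$yhy^{-1}=xhx^{-1}$ on $P$.
\end{proof}

\subsection{Limits of irreducible characters}
A function on $\GL_n(R/J)$ will be evaluated on $\GL_n(R)$ by reduction
modulo $J$.

\begin{thm}\label{limits}
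Let $R$ be $\bZ$ or $\fo$, let $F$ be a finite subset of $\GL(R)$, and let
$\varepsilon>0$. There is an integer $n_0$ with the following property. For
every $n\ge n_0$, every nonzero ideal $J$ of $R$ and every irreducible
character $\eta$ of $\GL_n(R/J)$, there is an indecomposable character
$\chi_{N,\theta}$ of $\GL(R)$ such that
\[
\left|\frac{\eta(g)}{\eta(1)}-\chi_{N,\theta}(g)\right|<\varepsilon
\qquad\text{for all }g\in F.
\]
\end{thm}

\begin{proof}
Suppose not. Then there are integers $n_i\to\infty$, finite quotients $A_i$ of
$R$, and normalized irreducible characters $\psi_i$ of $\GL_{n_i}(A_i)$ for
which the conclusion fails. Let $\cU$ be a nonprincipal ultrafilter on $\bN$
and let $A$ be the ultraproduct of the rings $A_i$. An element of $\GL_s(A)$
is represented by a sequence $g_i\in\GL_s(A_i)$, and
$\psi(g)=\lim_\cU\psi_i(g_i)$ defines a character of $\GL(A)$. It suffices to
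prove that its pullback to $\GL(R)$ is indecomposable, because this pullback
is within $\varepsilon$ of some $\psi_i$ on $F$.

Let $g,h\in\GL_d(R)$. For $n_i\ge4d$ choose a generic
$y_i\in\GL_{4d}(A_i)$ which maximizes
\[
\Delta_i=|\psi_i(gy_ihy_i^{-1})-\psi_i(g\oplus h)|.
\]
The sequence $(y_i)$ defines a generic element of $\GL_{4d}(A)$, so
$\lim_\cU\Delta_i=0$ by Lemma~\ref{generic}. Since $\psi_i$ is irreducible,
Schur's lemma gives
\[
\psi_i(g)\psi_i(h)=\frac1{|\GL_{n_i}(A_i)|}
\sum_{x\in\GL_{n_i}(A_i)}\psi_i(gxhx^{-1}).
\]
Separating the generic $x$ from the rest and using Lemma~\ref{bounded}, we get
\[
|\psi_i(g)\psi_i(h)-\psi_i(g\oplus h)|
\le\Delta_i+4\sum_{q\ge2}q^{2d-n_i}.
\]
Therefore $\psi(g)\psi(h)=\psi(g\oplus h)$. A pair of elements with disjoint
supports can be brought to this block form by a permutation matrix, so
Lemma~\ref{multiplicative} completes the proof.
\end{proof}

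The integer $n_0$ does not depend on $J$. For example, once $n$ is large, the
ratio $\eta(e_{12}(1))/\eta(1)$ is within $\varepsilon$ of the set
$\{1,\frac12,\frac13,\dots\}\cup\{0\}$ for every $m$ and every irreducible
character $\eta$ of $\GL_n(\bZ/m)$.

\subsection{Grassmannians}
It remains to see which limits occur. Let $N$ be a finite $\fo_\ell$-module,
and let $\cF_{N,n}$ be the permutation representation of $\GL_n(\fo_\ell)$ on
the submodules of $\fo_\ell^n$ isomorphic to $N$. These are the
representations studied in \cite{BO,OS}.

\begin{prop}\label{grassmannian}
The normalized character of $\cF_{N,n}$ tends to $\chi_{N,1}$ as
$n\to\infty$. So does the normalized character of an irreducible constituent
of $\cF_{N,n}$ of largest dimension.
\end{prop}

\begin{proof}
Let $g\in\GL_d(\fo_\ell)$ and let $f=(f_1,\dots,f_n):N\to\fo_\ell^n$ be a
uniformly random homomorphism. Conditioned on being injective, $f$ has a
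uniformly distributed image. With probability tending to $1$, the map
$(f_{d+1},\dots,f_n)$ is already injective. In that case $g$ preserves the
image of $f$ if and only if $gf=f$. As $\Hom(N,\fo_\ell)$ is the Pontryagin
dual of $N$, the event $gf=f$ has probability $\varphi_N(g-1)$ by
\eqref{fixed}. This proves the first assertion.

The ring $\fo_\ell$ is self-injective, so an isomorphism between submodules of
$\fo_\ell^n$ extends to an automorphism. Hence the orbit of a pair of
submodules $(x,y)$ is determined by the isomorphism type of the triple
$(x+y,x,y)$. The dimension of the Hecke algebra of $\cF_{N,n}$ is therefore
bounded independently of $n$, and so is the number of constituents counted
with multiplicity. A largest constituent thus accounts for a proportion of
$\dim\cF_{N,n}$ which is bounded away from zero. Every limit point of its
normalized character then occurs with positive weight in a convex
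decomposition of $\chi_{N,1}$. By Proposition~\ref{existence}, it equals
$\chi_{N,1}$.
\end{proof}

\begin{cor}
Fix $\ell$. The pointwise limits of normalized irreducible characters of
$\GL_n(\fo_\ell)$, as $n\to\infty$, are exactly the functions
\eqref{localformula} with $\omega\in\Hom(\fo_\ell^\times,\bT)$.
\end{cor}

\begin{proof}
By Theorem~\ref{limits}, such a limit is multiplicative on elements with
disjoint supports. So it has the form \eqref{localformula}, by
Lemma~\ref{multiplicative} and Corollary~\ref{local}. Conversely, the
functions \eqref{localformula} with all $m_j$ finite are obtained from
Proposition~\ref{grassmannian} by twisting with $\omega\circ\det$. The
remaining ones are pointwise limits of these, and a diagonal argument applies
because $\GL(\fo_\ell)$ is countable.
\end{proof}

\end{document}
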